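\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\title{Macroscopic observables and commuting matrices:\\ the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well the extensive observables of $N$ quantum spins can be approximated in norm by commuting operators on the same Hilbert space. For any $m$ few-body observables an error $O(\sqrt{mN})$ is possible, with no assumption on geometry or translation invariance. For fixed $m\ge2$ the order $\sqrt N$ is optimal, which gives the sharp form of Ogata's theorem on a problem of von Neumann. We also show that an error $o(N)$ can be guaranteed exactly when $\log m=o(N)$.
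\end{abstract}

\section{Introduction}

In 1929 von Neumann based his quantum ergodic theorem on a working hypothesis: the macroscopic quantities of a large system, which do not commute, may be replaced by nearby quantities which do (\cite{vN}; see also \cite{GLTZ}). The joint eigenspaces of the replacements are the macrostates. The error made in the replacement is therefore the finest resolution at which one can speak of macrostates, and one would like to know how small it can be.

For spin systems the question has a precise form. Fix $d\ge2$ and $k\ge1$, and let $H_N=(\C^d)^{\otimes N}$. Call a self-adjoint operator $A$ on $H_N$ \emph{$k$-local} if
\begin{equation}\label{local}
A=c\cdot1+\sum_{1\le|X|\le k}a_X,\qquad \sum_{X\ni i}\|a_X\|\le1\quad(1\le i\le N),
\end{equation}
where $c\in\R$ and $a_X$ is a self-adjoint operator acting on the sites in $X\subset\{1,\dots,N\}$. Up to a constant factor, this class contains the sums of translates of a local operator on any lattice, as well as disordered and mean-field interactions. The macroscopic observable attached to $A$ is $A/N$. Given $k$-local operators $A_1,\dots,A_m$, for which $\ep$ are there self-adjoint operators $Y_1,\dots,Y_m$ on $H_N$ with
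\begin{equation}\label{problem}
Y_iY_j=Y_jY_i\quad\text{and}\quad\|A_j-Y_j\|\le\ep,\qquad1\le i,j\le m\,?
\end{equation}
Let $\Delta_{d,k}(m,N)$ be the infimum of those $\ep$ which work for all such $m$-tuples. Scalars show that $\Delta_{d,k}(m,N)\le N$.

One has $\|[A_i,A_j]\|\le2kN$. So for $m=2$, Lin's theorem \cite{Lin97} gives the error $o(N)$, and the estimate of Kachkovskiy and Safarov \cite{KS} gives $O(\sqrt N)$. For $m\ge3$ small commutators are not enough \cite{Dav}. The obstruction occurs in the simplest spin system: after restriction to the symmetric subspace of $(\C^2)^{\otimes N}$, the three components of the total spin stay at a distance of order $N$ from all commuting triples \cite{HL}.

Nevertheless, Ogata \cite{Og} proved that the error $o(N)$ is possible on the whole space for finitely many fixed, translation invariant observables of a spin chain. Her proof gives no rate. Herrera \cite{Her} obtained the error $O(N^{6/7})$ for sums of translates of one-site operators when $d=2$. To our knowledge, no rate was known for $m\ge3$ in any other case, and the correct order was unknown even for the total spin.

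Our first theorem settles the question of the rate.

\begin{thm}\label{T1}
For $d\ge2$ and $k\ge1$ there is a constant $C(d,k)$ with the following property. Let $N,m\ge1$ and let $A_1,\dots,A_m$ be $k$-local operators on $H_N$. Then there are commuting self-adjoint operators $Y_1,\dots,Y_m$ on $H_N$ such that
\[
\|A_j-Y_j\|\le C(d,k)\sqrt{mN},\qquad1\le j\le m.
\]
If every $A_j$ is a real matrix, then every $Y_j$ can be chosen real.
\end{thm}

The number of observables may in fact be far larger than the number of sites.

\begin{thm}\label{T2}
Theorem \ref{T1} remains true with $\sqrt{mN}$ replaced by
\[
N\Bigl(\frac{\log2m}{N}\Bigr)^{1/(4k+2)}.
\]
\end{thm}

Together with the lower bounds of Proposition \ref{Plower}, these results give the following.

\begin{cor}\label{Cor}
Fix $d\ge2$ and $k\ge1$.

{\rm(i)} For each fixed $m\ge2$, $\Delta_{d,k}(m,N)$ lies between two positive constant multiples of $\sqrt N$.

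{\rm(ii)} For any sequence $m_N$, one has $\Delta_{d,k}(m_N,N)=o(N)$ if and only if $\log m_N=o(N)$.
\end{cor}

The plan of the proof comes from Lin's recent work \cite{Lin24} on almost commuting operators in infinite dimensions. He shows that such a tuple is close to a commuting one if its synthetic spectrum is close to its essential synthetic spectrum. In Section 4 of that paper a commuting summand of infinite multiplicity is split off from the tuple. The remainder becomes close to a commuting tuple once an auxiliary commuting tuple is added to it, and the auxiliary tuple is found inside the summand already split off.

A matrix has no essential spectrum, and we replace it by a comparison of finite multiplicities. If a point of the approximate joint spectrum is moved a short way toward the value at infinite temperature, its multiplicity grows by an exponential factor (Proposition \ref{Pgrowth}). We construct an auxiliary tuple which uses only points that have been moved in this way (Lemma \ref{Lstable}), so there is room for it inside the given tuple. The idea that entropy supplies the multiplicities needed for absorption is due to Ogata, who used the concavity of the mean entropy in the thermodynamic limit. We use the depolarizing semigroup, which works at the scale $\sqrt N$ and requires no convexity.

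Several tools are borrowed. The measurement in Section 3 is of the kind used for classical shadows \cite{HKP}. Lemma \ref{Lgauss} is an estimate of Combes--Thomas type \cite{CT}; compare the concentration inequalities in \cite{DR}. Lemma \ref{Lhyper} follows Bonami's argument; see \cite{MO} for qubits. The sampling in Proposition \ref{Padm} is modelled on \cite{KT}. Lemma \ref{Lstable} is a finite version of the Eilenberg swindle used in coarse $K$-theory \cite{HR}. The only outside result needed in the proofs, beyond standard matrix analysis, is McDiarmid's inequality.

Section 2 fixes notation and proves two elementary lemmas. Section 3 describes a joint measurement of all $k$-local operators. Section 4 introduces synthetic multiplicities and proves that they grow. Section 5 contains the absorption argument and the proofs of Theorems \ref{T1} and \ref{T2}. Section 6 gives the lower bounds and some closing remarks.

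\section{Preliminaries}

Throughout, $C$ denotes a constant which depends only on $d$ and $k$ and may change from line to line. All Hilbert spaces are finite dimensional. We put $M=mk$.

\begin{df}\label{Dtuple}
For $x\in\R^M$ put $|x|=\max_\mu|x_\mu|$. Let $\Lip$ be the set of functions $g:\R^M\to\R$ with $|g(x)-g(x')|\le|x-x'|$ for all $x,x'$.

A \emph{tuple} is an $M$-tuple $B=(B_\mu)$ of self-adjoint operators on one Hilbert space. Write $B\approx_rB'$ if there is a unitary $U$ with $\|UB_\mu U^*-B'_\mu\|\le r$ for all $\mu$. Errors add when two such relations are composed. They do not add under direct sums: if $B^t\approx_rB'^t$ for each $t$, then $\bigoplus_tB^t\approx_r\bigoplus_tB'^t$.

If $Q$ is a projection, $B_Q$ denotes the compression of $B$ to the range of $Q$. Then
\begin{equation}\label{split}
B\approx_rB_Q\oplus B_{1-Q}\quad\text{whenever}\quad\max_\mu\|[Q,B_\mu]\|\le r.
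\end{equation}
\end{df}

\begin{df}\label{Ddiff}
A real function $g$ of $N$ variables has \emph{differences at most $\ell$} if changing any one variable changes $g$ by at most $\ell$. If the variables are independent random variables, McDiarmid's inequality \cite{McD} states that
\begin{equation}\label{mcd}
\Prob(g-\mathbb{E}g\ge u)\le\exp\bigl(-2u^2/(\ell^2N)\bigr),\qquad u\ge0.
\end{equation}
\end{df}

\begin{df}\label{Ddep}
Let $\tau$ be the normalized trace on a matrix algebra, and put $\|a\|_p=\tau(|a|^p)^{1/p}$. For $0\le\theta\le1$, let $T_\theta$ be the $N$-fold tensor power of the depolarizing map
\[
a\mapsto\theta a+(1-\theta)\tau(a)1
\]
on $M_d(\C)$. It maps density matrices to density matrices and is self-adjoint for the trace inner product. The algebra $B(H_N)$ is an orthogonal sum of subspaces, indexed by $0\le w\le N$, on which $T_\theta$ acts as $\theta^w$.
\end{df}

\begin{lem}\label{Lhyper}
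Let $F$ be a projection on $H_N$, let $0<\alpha\le1$ and let $0\le\theta\le(3d)^{-\alpha}$. Then
\[
\|T_\theta F\|_2^2\le\tau(F)^{1+\alpha/2}.
\]
\end{lem}

\begin{proof}
Put $\eta=1/(3d)$. We first show, by induction on $N\ge0$, that $\|T_\eta a\|_4\le\|a\|_2$ for all $a$. The case $N=0$ is trivial. Choose an orthonormal basis of $M_d(\C)$ consisting of unitaries and containing $1$, and write $a=1\otimes a_1+\sum_{u\ne1}u\otimes a_u$. Put $s=\|a_1\|_2$ and $t=(\sum_{u\ne1}\|a_u\|_2^2)^{1/2}$, so that $\|a\|_2^2=s^2+t^2$. Then $T_\eta a=x+y$, where
\[
x=1\otimes T_\eta a_1,\qquad y=\eta\sum_{u\ne1}u\otimes T_\eta a_u.
\]
By induction, $\|x\|_4\le s$ and $\|y\|_4\le\eta dt=t/3$. In the expansion of $\tau(|x+y|^4)$, the terms with exactly one factor $y$ or $y^*$ vanish. H\"older's inequality gives
\[
\|T_\eta a\|_4^4\le s^4+6s^2(t/3)^2+4s(t/3)^3+(t/3)^4\le(s^2+t^2)^2.
\]

By duality, $\|T_\eta F\|_2^2\le\|F\|_{4/3}^2=\tau(F)^{3/2}$. Let $c_w$ be the squared $2$-norm of the component of $F$ on which $T_\theta$ acts as $\theta^w$. Then $\sum_wc_w=\tau(F)$, and
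\[
\|T_\theta F\|_2^2\le\sum_w\eta^{2w\alpha}c_w\le\Bigl(\sum_w\eta^{2w}c_w\Bigr)^\alpha\Bigl(\sum_wc_w\Bigr)^{1-\alpha}\le\tau(F)^{1+\alpha/2}.\qedhere
\]
\end{proof}

\begin{df}\label{Dflow}
Suppose that degrees $w_1,\dots,w_M\in\{1,\dots,k\}$ and a step length $L>0$ are given. For $0\le\theta\le1$ define $\varphi_\theta:\R^M\to\R^M$ by $(\varphi_\theta x)_\mu=\theta^{w_\mu}x_\mu$. If $x\ne0$, then $|\varphi_\theta x|$ increases strictly from $0$ to $|x|$ as $\theta$ goes from $0$ to $1$. For an integer $t\ge0$, let $\psi_t(x)$ be the unique point of the form $\varphi_\theta x$ with
\[
|\psi_t(x)|=\max\{|x|-tL,0\}.
\]
Thus $\psi_0$ is the identity, and $\psi_t(x)=0$ when $|x|\le tL$.
\end{df}

\begin{lem}\label{Lflow}
For all $x,x'\in\R^M$ and $t\ge0$,
\[
|\psi_t(x)-\psi_t(x')|\le(2k+1)|x-x'|\quad\text{and}\quad|\psi_{t+1}(x)-\psi_t(x)|\le kL.
\]
\end{lem}

\begin{proof}
For $u\in\R^M$ and $0\le s\le1$ we have $|\varphi_su|\le s|u|$, and hence
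\[
|u-\varphi_su|\le(1-s^k)|u|\le k(1-s)|u|\le k(|u|-|\varphi_su|).
\]
Let $y=\varphi_\theta x$ and $y'=\varphi_{\theta'}x'$ with $\theta'\le\theta$, and put $u=\varphi_\theta x'$. Then $|u-y|\le|x-x'|$, and $y'=\varphi_su$ for some $s\in[0,1]$. Therefore
\[
|y-y'|\le|x-x'|+k(|u|-|y'|)\le(k+1)|x-x'|+k\bigl||y|-|y'|\bigr|.
\]
The last bound is symmetric in the two points, and both assertions follow from it.
\end{proof}

\section{A joint measurement}

\begin{df}\label{Dmeas}
Fix a basis $b_1,\dots,b_{d^2-1}$ of the real space of traceless self-adjoint $d\times d$ matrices, such that each $b_a$ is a contraction and is either real or purely imaginary. Let $S$ be the set of pairs $(a,\pm)$, and put $q=|S|=2(d^2-1)$. Define
\[
E_{(a,\pm)}=\frac{1\pm b_a}{q},\qquad h_a(a',\pm)=\pm\frac q2\,\delta_{aa'}.
\]
Then $E_s\ge0$, $\sum_sE_s=1$ and $\tau(E_s)=1/q$. Moreover $\sum_sh_a(s)=0$ and $\sum_sh_a(s)E_s=b_a$.

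Let $\Omega=S^N$. For $\omega\in\Omega$ put $E_\omega=E_{\omega_1}\otimes\cdots\otimes E_{\omega_N}$. Define an isometry
\[
V:H_N\to H_N\otimes\ell^2(\Omega),\qquad V\xi=\sum_\omega E_\omega^{1/2}\xi\otimes e_\omega,
\]
and put $P=VV^*$. Since $V$ is a tensor power, $P=P_1\cdots P_N$, where the projection $P_i$ acts on the $i$-th factor $\C^d\otimes\ell^2(S)$.

Functions on $\Omega$ act on $H_N\otimes\ell^2(\Omega)$ by multiplication. Put
\[
E(g)=V^*gV=\sum_\omega g(\omega)E_\omega.
\]
We write $E[\,\cdot\,]$ for the value of $E$ on the indicator function of the event in brackets. The \emph{outcome} of a density matrix $\rho$ is the random element of $\Omega$ with law $\omega\mapsto\Tr(\rho E_\omega)$.
\end{df}

\begin{lem}\label{Lsymbol}
There is $\ell=\ell(d,k)\ge1$ with the following property. Given $k$-local operators $A_1,\dots,A_m$, there are degrees $w_\mu\in\{1,\dots,k\}$ and real functions
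\[
f_\mu=\sum_{|X|=w_\mu}f_{\mu,X}\quad\text{on }\Omega,\qquad1\le\mu\le M,
\]
such that:

{\rm(i)} $f_{\mu,X}$ depends only on the variables in $X$, and has mean zero in each of them;

{\rm(ii)} $\sum_{X\ni i}\|f_{\mu,X}\|_\infty\le\ell/2$ for every site $i$;

{\rm(iii)} each $A_j$ is a real scalar plus a sum of $k$ of the operators $B_\mu:=E(f_\mu)$.
\end{lem}

\begin{proof}
Expand each term $a_X$ of $A_j$ in tensor products of $1,b_1,\dots,b_{d^2-1}$. The coefficients are real, and the sum of their absolute values is at most $C\|a_X\|$. A product with factors $b_{a_i}$ at the sites of $X'\subset X$, and $1$ elsewhere, equals $E(\prod_{i\in X'}h_{a_i}(\omega_i))$. For $\mu=(j,w)$, let $f_\mu$ collect all terms coming from $A_j$ with $|X'|=w$.
\end{proof}

{\bf From now on we fix such $f=(f_\mu):\Omega\to\R^M$ and $B=(B_\mu)$.} Each $f_\mu$ has mean zero and differences at most $\ell$, and $|f|\le\ell N$. For $g\in\Lip$ the function $g\circ f$ also has differences at most $\ell$. Put
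\[
G(g)=E(g\circ f).
\]
For the $\mu$-th coordinate function $g$, this is $B_\mu$.

\begin{lem}\label{Lgauss}
Let $g:\Omega\to\R$ have differences at most $\ell$. Then $\|[g,P]\|\le2\ell\sqrt N$, and for $a\in\R$ and $u\ge0$,
\[
\|1_{\{g\ge a+u\}}\,P\,1_{\{g\le a\}}\|\le\exp\bigl(-u^2/(2\ell^2N)\bigr).
\]
\end{lem}

\begin{proof}
Fix $i$ and $\lambda\in\R$. Write $g=g_0+g_1$, where $g_0$ does not depend on $\omega_i$ and $|g_1|\le\ell/2$. Then $g_0$ commutes with $P_i$, so
\[
Q:=e^{\lambda g}P_ie^{-\lambda g}=e^{\lambda g_1}P_ie^{-\lambda g_1}.
\]
The derivation $\delta=[g_1,\,\cdot\,]$ has norm at most $\ell$, and $Q-Q^*=\sinh(\lambda\delta)(2P_i-1)$. Hence $\|Q-Q^*\|\le\sinh(|\lambda|\ell)$. Since $Q$ is idempotent,
\[
QQ^*+(1-Q)^*(1-Q)=1+(Q-Q^*)^*(Q-Q^*),
\]
and so $\|Q\|\le\cosh(\lambda\ell)$. Multiplying over $i$, we obtain
\begin{equation}\label{weight}
\|e^{\lambda g}Pe^{-\lambda g}\|\le\exp(\lambda^2\ell^2N/2).
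\end{equation}

The same bound holds for complex $\lambda$ with $|\lambda|$ on the right, because $e^{isg}$ is unitary for real $s$. Cauchy's estimate on the circle $|\lambda|=1/(\ell\sqrt N)$ gives $\|[g,P]\|\le\sqrt e\,\ell\sqrt N$. For $\lambda\ge0$, \eqref{weight} bounds the second norm in the lemma by $\exp(-\lambda u+\lambda^2\ell^2N/2)$. Take $\lambda=u/(\ell^2N)$.
\end{proof}

\begin{df}\label{Dadm}
Let $0<R\le N$, and put
\[
\gamma=\frac{R^2}{\ell^2N}.
\]
Choose a maximal subset $Z\subset f(\Omega)$ whose points are at mutual distance at least $R$. We call $R$ \emph{admissible} if $\gamma\ge200+\log M$ and
\begin{equation}\label{count}
\#\{z\in Z:|z-x|\le rR\}\le e^{\gamma r/100}\quad\text{for all }x\in\R^M\text{ and }r\ge1.
\end{equation}
\end{df}

\begin{prop}\label{Padm}
There is $C_0=C_0(d,k)\ge2$ such that $R\le N$ is admissible whenever
\begin{equation}\label{Rchoice}
R\ge C_0\sqrt{mN}\qquad\text{or}\qquad R\ge C_0N\Bigl(\frac{\log2m}N\Bigr)^{1/(4k+2)}.
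\end{equation}
\end{prop}

\begin{proof}
In the first case we may arrange that $\gamma\ge200M$, and then $\gamma\ge200+\log M$. Comparing volumes of cubes bounds the left side of \eqref{count} by $(2r+1)^M\le e^{2Mr}$, as required.

In the second case, $R\le N$ forces $\log2m\le N$. Hence $R\ge C_0\sqrt{N\log2m}$, and $\gamma\ge200+\log M$ if $C_0$ is large. Put $p=\gamma/(1000N\log q)$, which is less than $1$. Let $\Gamma$ be a random set of sites, containing each site independently with probability $p$. Define
\[
f_\mu^\Gamma=p^{-w_\mu}\sum_{X\subset\Gamma,\ |X|=w_\mu}f_{\mu,X}.
\]
Fix $\omega$. As a function of the $N$ indicator variables of $\Gamma$, $f^\Gamma_\mu(\omega)$ has mean $f_\mu(\omega)$ and differences at most $\ell p^{-k}$. By \eqref{mcd},
\[
\Prob\bigl(|f^\Gamma(\omega)-f(\omega)|\ge R/2\bigr)\le2M\exp(-\gamma p^{2k}/2).
\]
Now $\gamma p^{2k}$ is a constant multiple of $N(R/N)^{4k+2}$. So this probability is at most $1/4$ if $C_0$ is large. Also $\Prob(|\Gamma|>4pN)\le1/4$.

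For each $z\in Z$ choose $\omega^z$ with $f(\omega^z)=z$. By averaging, there is a set $\Gamma$ with $|\Gamma|\le4pN$ such that $|f^\Gamma(\omega^z)-z|<R/2$ for at least half of the points $z\in Z$. For these points the restrictions $\omega^z|_\Gamma$ are distinct. Therefore
\[
\#Z\le2q^{4pN}=2e^{\gamma/250}\le e^{\gamma/100}.\qedhere
\]
\end{proof}

\section{Synthetic multiplicities}

In this section $R$ is admissible. In particular $\ell\sqrt N\le R$. The synthetic spectrum of \cite{Lin24} records the cells on which a test operator has large norm. We shall need to count how many large eigenvalues the test operator has.

\begin{df}\label{Dmult}
Assign to each point of $f(\Omega)$ a point of $Z$ at distance less than $R$. This partitions $\Omega$ into sets $\Omega_z$ ($z\in Z$), with $|f-z|<R$ on $\Omega_z$. Let $\chi_z$ be the indicator function of $\Omega_z$. The \emph{synthetic multiplicity} $\nu(z)$ is the number of eigenvalues of $E(\chi_z)$ which exceed $e^{-\gamma/4}$, counted with multiplicity.

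For $y\in\R^M$, let $K(y)\subset H_N$ be the spectral subspace of $E[\,|f-y|\le3R\,]$ for the interval $[1/2,1]$.
\end{df}

The next lemma places $B$ in a corner of a commuting tuple with multiplicities $\nu(z)$.

\begin{lem}\label{Ldilate}
There are a Hilbert space $\cE=\bigoplus_{z\in Z}\cE_z$ with $\dim\cE_z=\nu(z)$ and an isometry $W:H_N\to\cE$ such that
\[
\|g(X)W-WG(g)\|\le9R\quad\text{for all }g\in\Lip.
\]
Here $X$ is the commuting tuple which equals $z$ on $\cE_z$.
\end{lem}

\begin{proof}
Let $\Pi_z\le\chi_z$ be the spectral projection of $\chi_zP\chi_z$ for $(e^{-\gamma/4},1]$. Let $\cE_z$ be its range, and put $\Pi=\sum_z\Pi_z$. The operators $\chi_zP\chi_z$ and $E(\chi_z)$ have the same non-zero eigenvalues, so $\dim\cE_z=\nu(z)$.

The blocks of $(1-\Pi)P$ are $(\chi_z-\Pi_z)P\chi_{z'}$. Each has norm at most $e^{-\gamma/8}$. If $|z-z'|=rR$ with $r\ge2$, then Lemma \ref{Lgauss}, applied to $|f-z'|$, also bounds this norm by $e^{-\gamma(r-2)^2/2}$. These bounds are symmetric in $z$ and $z'$. By the Schur test and \eqref{count},
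\[
\|(1-\Pi)P\|\le e^{3\gamma/100}e^{-\gamma/8}+\sum_{n\ge4}e^{\gamma n/100}e^{-\gamma(n-3)^2/2}\le\frac12.
\]
Hence $T=\Pi V$ satisfies $3/4\le T^*T\le1$. Put $W=T(T^*T)^{-1/2}$.

Let $g\in\Lip$. By Lemma \ref{Lgauss},
\[
\|(g\circ f)V-VG(g)\|=\|(1-P)(g\circ f)V\|\le2R.
\]
The function $\sum_zg(z)\chi_z$ is uniformly within $R$ of $g\circ f$, commutes with $\Pi$, and acts as $g(X)$ on $\cE$. Thus $\|g(X)T-TG(g)\|\le3R$, and consequently $\|[G(g),T^*T]\|\le6R$. Expanding $(T^*T)^{-1/2}$ in powers of $1-T^*T$ gives
\[
\|[G(g),(T^*T)^{-1/2}]\|\le\tfrac12(3/4)^{-3/2}\cdot6R\le5R.
\]
The required norm is therefore at most $3R(4/3)^{1/2}+5R\le9R$.
\end{proof}

\begin{lem}\label{Lloc}
If $y\in\R^M$, $v\in K(y)$ and $g\in\Lip$, then $\|(G(g)-g(y))v\|\le10R\|v\|$.
\end{lem}

\begin{proof}
Let $\chi$ be the indicator function of $\{|f-y|\le3R\}$. We may write $v=V^*\chi Vu$ with $\|u\|\le2\|v\|$. Put $h=g\circ f-g(y)$. Then
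\[
(G(g)-g(y))v=V^*hP\chi Vu=V^*h\chi Vu+V^*[h,P]\chi Vu.
\]
Now $\|h\chi\|\le3R$, and $\|[h,P]\|\le2R$ by Lemma \ref{Lgauss}.
\end{proof}

The following estimate takes the place of the hypothesis on the essential spectrum in \cite{Lin24}. The maps $\varphi_\theta$ are formed with the degrees from Lemma \ref{Lsymbol}.

\begin{prop}\label{Pgrowth}
Let $z\in Z$ with $r:=|z|/R>8$, and let $0\le\theta\le(3d)^{-8/r}$. Then
\[
\dim K(\varphi_\theta z)\ge\tfrac19\,e^{\gamma r}\,\nu(z).
\]
\end{prop}

\begin{proof}
We may assume that $\nu(z)>0$. Let $F$ be the spectral projection of $E(\chi_z)$ for $(e^{-\gamma/4},1]$. Put $\rho=F/\nu(z)$, $\sigma=T_\theta\rho$ and $y=\varphi_\theta z$.

\emph{The outcome of $\rho$ is near $z$.} Let $v$ be a unit vector in the range of $F$. Write $v=E(\chi_z)u$ with $u$ in that range. Then $Vv=P\chi_zVu$ and $\|\chi_zVu\|^2=\la v,u\ra\le e^{\gamma/4}$. By Lemma \ref{Lgauss},
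\[
\|1_{\{|f-z|\ge2R\}}Vv\|\le e^{-\gamma/2}e^{\gamma/8}\le1/10.
\]
Hence
\begin{equation}\label{near}
\Tr\bigl(\rho\,E[\,|f-z|<2R\,]\bigr)\ge0.99.
\end{equation}

\emph{The projection $F$ is small.} By \eqref{near}, $0.99\,\tau(F)\le\tau(E[\,|f-z|<2R\,])$. The right side is the probability that $|f-z|<2R$ under the uniform measure on $\Omega$. Choose $\mu$ with $|z_\mu|=|z|$. On this event, $f_\mu$ has the sign of $z_\mu$ and $|f_\mu|\ge|z|/2$. By \eqref{mcd} the probability is at most $e^{-\gamma r^2/2}$. Therefore $\tau(F)\le e^{-\gamma r^2/4}$. Lemma \ref{Lhyper}, with $\alpha=8/r$, now gives
\begin{equation}\label{purity}
\Tr\sigma^2=\frac{d^N\|T_\theta F\|_2^2}{\nu(z)^2}\le\frac{\tau(F)^{4/r}}{\nu(z)}\le\frac{e^{-\gamma r}}{\nu(z)}.
\end{equation}

\emph{The outcome of $\sigma$ is near $y$.} The one-site depolarizing map sends $E_s$ to $\theta E_s+(1-\theta)q^{-1}\sum_{s'}E_{s'}$. So the outcome $\omega'$ of $\sigma$ can be obtained from the outcome $\omega$ of $\rho$ by resampling each coordinate uniformly with probability $1-\theta$, independently of the others. Given $\omega$, the coordinates of $\omega'$ are independent. By Lemma \ref{Lsymbol}(i), the conditional mean of $f(\omega')$ is $\varphi_\theta f(\omega)$. By \eqref{mcd},
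\[
\Prob\bigl(|f(\omega')-\varphi_\theta f(\omega)|\ge R\bigr)\le2Me^{-2\gamma}\le1/10.
\]
Since $\varphi_\theta$ is a contraction, \eqref{near} yields $\Tr(\sigma E[\,|f-y|\le3R\,])\ge0.89$.

Let $Q$ be the projection onto $K(y)$. Then $E[\,|f-y|\le3R\,]\le Q+\frac12$, so $\Tr(\sigma Q)\ge1/3$. By the Cauchy--Schwarz inequality, $1/9\le\Tr(\sigma^2)\dim K(y)$. Now apply \eqref{purity}.
\end{proof}

\section{Absorption}

We first prove a stable approximation result. Its error is independent of $M$ and of the size of the spectrum, and the auxiliary tuple is explicit.

\begin{lem}\label{Lstable}
Let $L$ and $\psi_t$ be as in Definition \ref{Dflow}. Let $Z\subset\R^M$ be finite, let $\cE=\bigoplus_{z\in Z}\cE_z$, and let $X$ be the commuting tuple which equals $z$ on $\cE_z$. Suppose that $Q$ is a projection on $\cE$ with
\[
\|[Q,g(X)]\|\le r\quad\text{for all }g\in\Lip.
\]
Define a commuting tuple by
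\begin{equation}\label{auxiliary}
D=\bigoplus_{z\in Z}\ \bigoplus_{1\le t<|z|/L}\bigl(\psi_t(z)1_{\cE_z}\oplus0_{\cE_z}\bigr).
\end{equation}
Then $X_Q\oplus D\approx_{(4k+2)r+kL}D'$ for some commuting tuple $D'$.
\end{lem}

\begin{proof}
Put $\cG_0=\cE$. For $t\ge1$ put
\[
\cF_t=\bigoplus_{|z|>tL}\cE_z,\qquad\cG_t=\cF_t+Q\cF_t.
\]
The spaces $\cG_t$ decrease, reduce $Q$, and are zero for large $t$. For $t\ge1$ the tuple $\psi_t(X)$ leaves $\cF_t$ invariant and vanishes on $\cF_t^\perp$. So $\cG_t$ reduces it. The restriction $D_t=\psi_t(X)|_{\cG_t}$ equals $\psi_t(z)$ on $\cE_z$ for $|z|>tL$. It equals $0$ on $\cG_t\ominus\cF_t$, whose dimension is at most $\dim\cF_t$. Thus $D$ is unitarily equivalent to the direct sum of $\bigoplus_{t\ge1}D_t$ and a zero tuple. It suffices to prove the lemma with $\bigoplus_{t\ge1}D_t$ in place of $D$.

Let $U_t$ and $U'_t$ be the compressions of $\psi_t(X)$ to $Q\cG_t$ and to $(1-Q)\cG_t$. Then $U_0=X_Q$. By Lemma \ref{Lflow} and \eqref{split},
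\begin{equation}\label{pair}
D_t\approx_{(2k+1)r}U_t\oplus U'_t,\qquad t\ge1.
\end{equation}
By Lemma \ref{Lflow} again, $U_{t-1}$ is within $kL$ of the compression of $\psi_t(X)$ to
\[
Q\cG_{t-1}=Q\cG_t\oplus Q(\cG_{t-1}\ominus\cG_t).
\]
The second summand lies in $\cG_t^\perp$, where $\psi_t(X)$ vanishes. Hence
\begin{equation}\label{shift}
U_{t-1}\approx_{kL}U_t\oplus0,\qquad t\ge1.
\end{equation}
Use \eqref{pair}, regroup the summands, and then use \eqref{shift} and \eqref{pair}:
\begin{align*}
U_0\oplus\bigoplus_{t\ge1}D_t
&\approx_{(2k+1)r}\bigoplus_{t\ge1}(U_{t-1}\oplus U'_t)\\
&\approx_{kL}\bigoplus_{t\ge1}(U_t\oplus U'_t\oplus0)
\approx_{(2k+1)r}\bigoplus_{t\ge1}(D_t\oplus0).
\end{align*}
All the sums are finite, and the last tuple commutes.
\end{proof}

\begin{thm}\label{Tmain}
Let $B$ be as in Lemma \ref{Lsymbol}, let $R$ be admissible, and let $\kappa\ge2^R$ be an integer. Then $B\otimes1_\kappa\approx_{CR}Y$ for some commuting tuple $Y$.
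\end{thm}

\begin{proof}
Put $L=8k\log(3d)\,R$. Take $\cE$, $X$ and $W$ from Lemma \ref{Ldilate}, and tensor each of them with $\C^\kappa$ or $1_\kappa$. Denote the results by $\tilde\cE$, $\tilde X$ and $\tilde W$, and put $\tilde G(g)=G(g)\otimes1_\kappa$. Let $D$ be the tuple \eqref{auxiliary} for $\tilde\cE$.

Thus $D$ is a direct sum of scalar tuples, indexed by a finite set $I$. There are two indices for each pair $(z,t)$ with $1\le t<|z|/L$. For $\beta\in I$, let $z_\beta$ be the corresponding point of $Z$, and put $r_\beta=|z_\beta|/R>8$. The summand has dimension $\kappa\nu(z_\beta)$, and its value $y_\beta$ is $\psi_t(z_\beta)$ or $0$.

\emph{Step 1: there is room for $D$ in $H_N\otimes\C^\kappa$.} In both cases $y_\beta=\varphi_\theta z_\beta$ for some $\theta$, and
\[
\theta^k|z_\beta|\le|y_\beta|\le|z_\beta|-L.
\]
So $\theta\le\exp(-L/(k|z_\beta|))=(3d)^{-8/r_\beta}$. By Proposition \ref{Pgrowth},
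\begin{equation}\label{room}
\dim K(y_\beta)\ge\tfrac19e^{\gamma r_\beta}\nu(z_\beta).
\end{equation}

Each $z$ accounts for at most $|z|/R$ indices. By \eqref{count},
\[
\sum_{\beta\in I}9e^{-\gamma r_\beta}\le\sum_{n\ge8}9(n+1)e^{\gamma(n+1)/100}e^{-\gamma n}\le\frac12.
\]
Next, $|z|/R\le r_0:=\ell N/R$ for all $z\in Z$. We have $r_0\ge1$ and $\gamma r_0=R/\ell$. Put $x=R/(100\ell)$, so that $r_0\le x$. By \eqref{count} again,
\[
\#I\le r_0\,\#Z\le xe^x\le\tfrac12e^{2x}\le\kappa/2.
\]
Hence the integers $\kappa_\beta=\lceil9e^{-\gamma r_\beta}\kappa\rceil$ have sum at most $\kappa$. Choose mutually orthogonal subspaces $J_\beta\subset\C^\kappa$ of dimensions $\kappa_\beta$. By \eqref{room}, we may choose subspaces
\[
K_\beta\subset K(y_\beta)\otimes J_\beta\quad\text{with}\quad\dim K_\beta=\kappa\nu(z_\beta).
\]

\emph{Step 2: splitting off $D$.} Identify $D$ with the tuple on $\bigoplus_\beta K_\beta$ which equals $y_\beta$ on $K_\beta$. Let $\iota$ be the inclusion of this space in $H_N\otimes\C^\kappa$. The spaces $H_N\otimes J_\beta$ are mutually orthogonal and are invariant under $\tilde G(g)$. So Lemma \ref{Lloc} gives
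\[
\|\tilde G(g)\iota-\iota\,g(D)\|\le10R,\qquad g\in\Lip.
\]
Put $Q_0=1-\iota\iota^*$. It follows that $\|[Q_0,\tilde G(g)]\|\le10R$ for all $g\in\Lip$. Taking coordinate functions and using \eqref{split}, we get
\begin{equation}\label{off}
B\otimes1_\kappa\approx_{20R}(B\otimes1_\kappa)_{Q_0}\oplus D.
\end{equation}

\emph{Step 3: absorbing the remainder.} Put $Q=\tilde WQ_0\tilde W^*$. By Lemma \ref{Ldilate} and Step 2,
\[
\|[Q,g(\tilde X)]\|\le9R+10R+9R\quad(g\in\Lip),\qquad(B\otimes1_\kappa)_{Q_0}\approx_{9R}\tilde X_Q.
\]
Lemma \ref{Lstable} shows that $\tilde X_Q\oplus D$ is within $CR$ of a commuting tuple. By \eqref{off}, so is $B\otimes1_\kappa$.
\end{proof}

The factor $\C^\kappa$ can be taken from the spin system itself.

\medskip
\noindent{\bf Proofs of Theorems \ref{T1} and \ref{T2}.}
Let $R$ be the smaller of the two lower bounds in \eqref{Rchoice}. Then $R\ge1$. Put $s=\lceil R\rceil\le2R$. If $N\le3R$, take for $Y_j$ the scalar in \eqref{local}.

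Otherwise put $N'=N-s$, so that $R\le N'$. Delete from each $A_j$ all terms which meet the last $s$ sites. This gives $k$-local operators $A'_j$ on $H_{N'}$ with
\[
\|A_j-A'_j\otimes1_\kappa\|\le s\le2R,\qquad\kappa=d^s\ge2^R.
\]
Apply Lemma \ref{Lsymbol} to $A'_1,\dots,A'_m$. Both bounds in \eqref{Rchoice} increase with $N$, so $R$ is admissible for this system by Proposition \ref{Padm}. By Theorem \ref{Tmain}, there are commuting self-adjoint operators on $H_{N'}\otimes\C^\kappa=H_N$ within $CR$ of the operators $B_\mu\otimes1_\kappa$. Taking sums as in Lemma \ref{Lsymbol}(iii), we obtain commuting $Y_j$ with $\|A_j-Y_j\|\le(kC+2)R$.

Suppose now that the $A_j$ are real. Replacing each $a_X$ by its entrywise real part, we may assume that all $a_X$ are real. Define an involution $\omega\mapsto\bar\omega$ of $\Omega$ by reversing the sign in each coordinate $(a,\pm)$ for which $b_a$ is imaginary. Then $E_{\bar\omega}=\overline{E_\omega}$. Only products with an even number of imaginary factors occur in the proof of Lemma \ref{Lsymbol}, so $f(\bar\omega)=f(\omega)$.

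The conjugation $\xi\otimes e_\omega\mapsto\bar\xi\otimes e_{\bar\omega}$ therefore commutes with $P$ and with every function of $f$, and $V$ intertwines it with the conjugation of $H_{N'}$. Hence $\Pi_z$, $W$, $G(g)$ and $K(y)$ are compatible with these conjugations. We may choose $J_\beta$ and $K_\beta$ invariant under conjugation, and then so are all the subspaces in Lemma \ref{Lstable}. Every unitary used above comes from an identity map, from $\tilde W$, from a rearrangement of summands, or from matching scalar summands of equal dimension. Each can be chosen to respect the conjugations, and then the $Y_j$ are real.
\qed

\section{Epilogue}

We end with the lower bounds. The first is an instance of Ozawa's uncertainty relation for joint measurements \cite{Oz}. The second is a counting argument.

\begin{prop}\label{Plower}
For $d\ge2$ there is $c(d)>0$ such that, for all $k,N\ge1$ and $m\ge2$,
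\[
\Delta_{d,k}(m,N)\ge c(d)\max\bigl\{\sqrt N,\ \min\{N,\log m\}\bigr\}.
\]
\end{prop}

\begin{proof}
Regard the Pauli matrices as $d\times d$ matrices by adding zero entries. Let $A_1=\sum_i\sigma^x_i$ and $A_2=\sum_i\sigma^y_i$, and let $\xi$ be the product state with all spins up. Then $\|A_1\xi\|=\|A_2\xi\|=\sqrt N$ and $|\la[A_1,A_2]\xi,\xi\ra|=2N$. Suppose that \eqref{problem} holds, and put $F_j=A_j-Y_j$. Then
\[
[A_1,A_2]=[A_1,F_2]+[F_1,A_2]-[F_1,F_2].
\]
Evaluating in $\xi$ gives $2N\le4\ep\sqrt N+2\ep^2$. So $\ep\ge(\sqrt2-1)\sqrt N$.

Next put $n=\min\{N,\lfloor\log m/\log2d\rfloor\}$. If $n=0$, the first bound suffices, so assume that $n\ge1$. Let $\mathcal P$ consist of the $2d$ rank one projections onto the standard basis and the Fourier basis of $\C^d$. Distinct $p,p'\in\mathcal P$ satisfy $\|p+p'\|\le1+2^{-1/2}<1.8$. Hence a state gives a value greater than $0.9$ to at most one element of $\mathcal P$.

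For each word $\mathbf p=(p_1,\dots,p_n)\in\mathcal P^n$, let $A_{\mathbf p}=\sum_{i\le n}p_i$, with $p_i$ acting on site $i$. These are $(2d)^n\le m$ operators, each of them $1$-local. Suppose that commuting self-adjoint operators $Y_{\mathbf p}$ approximate them within $\ep$, and fix a joint orthonormal eigenbasis.

The eigenvalue $n$ of $A_{\mathbf p}$ has multiplicity $d^{N-n}$. So $Y_{\mathbf p}$ has at least $d^{N-n}$ eigenvalues in $[n-\ep,\infty)$, and at least $d^{N-n}$ basis vectors $v$ satisfy
\begin{equation}\label{serve}
\la A_{\mathbf p}v,v\ra\ge n-2\ep.
\end{equation}
There are $d^N$ basis vectors, so some $v$ satisfies \eqref{serve} for at least $2^n$ words. For such a word, $\la p_iv,v\ra\le0.9$ at no more than $20\ep$ sites. At every other site, $p_i$ is determined by $v$. Therefore
\[
2^n\le\sum_{j\le20\ep}\binom nj(2d)^j\le(4d)^{20\ep}(3/2)^n.
\]
This gives $\ep\ge n\log(4/3)/(20\log4d)$.
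\end{proof}

Corollary \ref{Cor} follows from Proposition \ref{Plower} and Theorems \ref{T1} and \ref{T2}.

\begin{rem}
The sufficiency in Corollary \ref{Cor}(ii) extends to interactions with terms of unbounded size. Suppose that the second condition in \eqref{local} holds, and that $\sum_{X\ni i,\,|X|>k}\|a_X\|\le\delta_k$ for all sites and all the observables, where $\delta_k\to0$ independently of $N$. Deleting the terms with $|X|>k$ costs at most $\delta_kN$. Theorem \ref{T2} then gives the error $o(N)$ whenever $\log m=o(N)$.

We have not determined the order of $\Delta_{d,k}(m,N)$ when $m$ is unbounded and subexponential in $N$. We do not claim that the factor $\sqrt m$ or the exponent $1/(4k+2)$ is optimal.
\end{rem}

\begin{rem}
For the three components of the total spin, approximants with error $o(N)$ cannot commute with the permutations of the sites. If they did, they would preserve the symmetric subspace, contrary to \cite{HL}. The proof shows how this obstruction disappears on the whole space. The symmetric subspace lies at the edge of the joint spectrum, where multiplicities are smallest. At a distance of order $\sqrt N$ from the edge, Proposition \ref{Pgrowth} supplies many more approximate joint eigenvectors, and these absorb it. Each layer is absorbed by the next in the same way, and Lemma \ref{Lstable} carries out all these steps at once, so that the errors do not accumulate. Thus von Neumann's macrostates exist at resolution $N^{-1/2}$ in the densities $A_j/N$, and in general at no finer order.
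\end{rem}

\end{document}
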